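\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Extending the Goldman--Parker theorem to non-ideal triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Goldman--Parker theorem says which complex hyperbolic ideal triangle groups are discretely embedded. Schwartz conjectured an extension to all $(p,q,r)$ triangle groups with $3\le p\le q\le r\le\infty$. We prove his conjecture when $q\ge20$ and when $p=3$. Only finitely many pairs $(p,q)$ remain. The proof does not use a computer.
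\end{abstract}
\maketitle

\section{Introduction}

Fix $3\le p\le q\le r\le\infty$, not all equal to $3$. Let $G$ be the $(p,q,r)$ reflection group of the hyperbolic plane. It is generated by involutions $\iota_1,\iota_2,\iota_3$, where $\iota_2\iota_3$, $\iota_3\iota_1$, $\iota_1\iota_2$ have orders $p,q,r$. A \emph{triangle representation} sends $\iota_1,\iota_2,\iota_3$ to the complex reflections $I_1,I_2,I_3\in PU(2,1)$ in the sides of a complex hyperbolic triangle with the corresponding angles $\pi/p,\pi/q,\pi/r$. These representations form a one-parameter family. Define
\[
W_A=I_1I_3I_2I_3,\qquad W_B=I_1I_2I_3 .
\]

For $p=\infty$, Goldman and Parker \cite{GP} conjectured that the representation is a discrete embedding exactly when $W_B$ is not elliptic. Schwartz proved this in \cite{S0} and again in \cite{S1}. In \cite{S2} he conjectured that, for every $(p,q,r)$, the representation is a discrete embedding exactly when neither $W_A$ nor $W_B$ is elliptic.

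The general conjecture is known when $p$ is sufficiently large, with no explicit threshold, by Schwartz's surgery theory \cite{S3}. It is also known for $(3,3,r)$, by Parker--Wang--Xie \cite{PWX} and Parker--Will \cite{PW}, and for $(4,4,\infty)$, by Jiang--Wang--Xie \cite{JWX}. Xu and Zhang \cite{XZ} give a sufficient condition for discreteness when $q=\infty$. Which word becomes elliptic first is studied in \cite{Gr,LP}. Here we prove the following.

\begin{theorem}\label{main}
Suppose that $q\ge20$, or $p=3$, or $(p,r)=(4,\infty)$. Then a $(p,q,r)$ triangle representation is a discrete embedding if and only if neither $W_A$ nor $W_B$ is elliptic.
\end{theorem}

The range $q\ge20$ allows every $p$, so it includes families that end at a parabolic $W_A$ and families that end at a parabolic $W_B$. We do not obtain the whole conjecture. For $4\le p\le q\le19$ we get only part of the expected interval of parameters, namely case (a) of Theorem \ref{cases}. The obstacle is that our estimate in part 2 of Technical Lemma I is too weak for small $q$.

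The orbit of the vertex $P$ with angle $\pi/p$ is indexed by the vertices of a tiling by $q$-gons and $r$-gons. We treat the distance from a point $x$ near $P$ as a height function on these vertices. Usually all ways of going down from a vertex lie in one tile, so the choice between them does not matter. The exceptions occur along orbits of conjugates of $W_B$. We detect them with invariant Hermitian forms, and show that they never occur for our $x$. It follows that the height is proper.

Several ingredients have precedents. Dirichlet half-spaces centered at a vertex are used in \cite{PWX}. Our Cap Lemma is a relative of Phillips's theorem on cyclic groups \cite{Ph}. The need to consider diagonals of tiles matches the analysis of elliptic cyclic groups in \cite{XZ}. The passage from local to global is a form of Newman's lemma \cite{N}. Gongopadhyay and Pratoussevitch \cite{GoP} recently reproved the ideal case by treating the reflected and the translated images of a Ford ball separately. Our odd and even neighbors play those two roles, and part 1 of Technical Lemma III corresponds to their height estimate.

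The first half of the paper is arranged as follows:
\begin{itemize}
\item Section \ref{s2}: background;
\item Section \ref{s3}: the tiling and its height function;
\item Section \ref{s4}: the proof.
\end{itemize}
Sections \ref{s5}--\ref{s7} contain the three technical lemmas that the proof needs.

\section{Background}\label{s2}

\subsection{Complex hyperbolic geometry}
See \cite{G} for details. The complex hyperbolic plane consists of the negative lines in $\C^{2,1}$. The Hermitian form is linear in its first variable. The reflection with unit polar vector $c$ is $I_c(y)=y-2\ip yc c$. It has determinant $-1$, and all our traces refer to these lifts. Put
\[
\Delta(I_c,I_{c'})=4-4|\ip c{c'}|^2,\qquad D_n=4\sin^2(\pi/n),\qquad D_\infty=0 .
\]
The product $I_cI_{c'}$ is elliptic if $\Delta>0$. The mirrors meet at angle $\pi/n$ when $\Delta=D_n$, and for finite $n$ the product then has eigenvalues $1,e^{\pm2\pi i/n}$.

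By \cite[Theorem 6.2.4]{G}, an element of $SU(2,1)$ with trace $T$ is elliptic if
\begin{equation}\label{gold}
|T|^4-8\Re T^3+18|T|^2-27
\end{equation}
is negative. This polynomial vanishes when there is a repeated eigenvalue.

\subsection{Triangle groups}
The polar vectors $c_1,c_2,c_3$ of a triangle form a basis. Write
\[
D=D_p,\quad E=D_q,\quad F=D_r,\qquad \tr W_B=1+K/2\pm i\nu\quad(\nu\ge0).
\]
Thus $3\ge D\ge E\ge F\ge0$. The trace of $W_B$ is $9-D-E-F$ minus a number of squared modulus $(4-D)(4-E)(4-F)$; see \cite{Pr}. This gives
\begin{gather}
\nu^2=8K-K^2/4-\mathcal E,\label{nu}\\
\mathcal E=K(D+E+F)+D^2+E^2+F^2-2(DE+EF+FD)+DEF,\notag\\
\Delta(I_1,I_3I_2I_3)=2D+2E-DE-F-K .\label{mut}
\end{gather}
If $W_A$ is not elliptic, then
\begin{equation}\label{KA}
K\ge2D+2E-DE-F .
\end{equation}
Exchanging $E$ with $F$ lowers the right side by $(E-F)(3-D)$, and then exchanging $D$ with $E$ lowers it by $(D-E)(3-F)$. So \eqref{KA} implies
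\begin{equation}\label{all}
\Delta(I_i,I_jI_lI_j)\le0\qquad\text{whenever }\{i,j,l\}=\{1,2,3\}.
\end{equation}

\begin{theorem}\label{cases}
Suppose $p<\infty$ and neither $W_A$ nor $W_B$ is elliptic. The representation is a discrete embedding in each of the following cases:
\[
\text{\rm(a) } K+2D\ge8;\qquad\qquad \text{\rm(b) } K+2D<8\text{ and }q\ge20 .
\]
\end{theorem}

This implies Theorem \ref{main}. The words $W_A,W_B$ have infinite order in $G$, so they are not elliptic in a discrete embedding. Conversely, the case $p=\infty$ is the theorem of \cite{S0,S1}. By \eqref{KA} we are in case (a) if $(p,r)=(4,\infty)$, and also if $p=3$ and $E+F\le4$. This leaves $(3,3,4)$ and $(3,3,5)$. By \cite{PWX}, a $(3,3,r)$ representation with $r\ge4$ is a discrete embedding whenever $W_A$ is not elliptic.

From now on we assume the hypotheses of Theorem \ref{cases}, in case (a) or (b).

\subsection{Coordinates}
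Let $P$ be the fixed vector of $I_2$ and $I_3$, with $\ip PP=-1$. Identify $P^\perp$ with $\C^2$. Write
\[
c_1=sP+te,\qquad s>0,\quad t=\sqrt{1+s^2},\quad |e|=1,\qquad \varphi=\pi/p .
\]
We can choose the coordinates, and $R\in\{I_2I_3,I_3I_2\}$, so that
\[
R|_{\C^2}=\operatorname{diag}(e^{-2i\varphi},e^{2i\varphi}),\qquad te=(\alpha_1e^{i\varphi},\alpha_2e^{-i\varphi}),\qquad\alpha_1\ge\alpha_2\ge0 .
\]
The element $W=RI_1$ is conjugate to $W_B^{\pm1}$. Its trace is $\tr R-2\ip{Rc_1}{c_1}$, so
\begin{equation}\label{Knu}
K=2s^2D,\qquad \nu=2(\alpha_1^2-\alpha_2^2)\sin2\varphi .
\end{equation}

\begin{lemma}\label{par}
In case {\rm(b)} we have $D\le2$, $E<0.098$, $K\ge1.9D$ and $K\ge3/4$. Moreover:
\begin{enumerate}
\item If $K\ge3/2$, then $\nu\ge3$.
\item If $K\le3/2$, then $D\le K/2$ and $8K-K^2\le\nu^2\le8K-K^2/4$.
\item If $K<1$, write $K=4k(1-k)$ with $k<1/2$, and put $\nu_k=2(1+k)\sqrt{1-k^2}$. Then $k\ge1/4$, $D\le4k^2$, and $\nu\ge\nu_k\ge2.42+0.64(K-3/4)$.
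\end{enumerate}
\end{lemma}

\begin{proof}
Since $p=3$ and $q\ge20$ would give case (a), we have $D\le2$. By \eqref{KA},
\[
K\ge K_0:=2D+E-DE\ge\max(2D-0.1,\,1.9D).
\]
Also by \eqref{KA}, $\mathcal E$ increases if we raise $F$ to $E$. Hence
\[
\mathcal E\le\mathcal E':=K(D+2E)+D^2-4DE+DE^2\le KD+D^2+K/5 .
\]
For $3/2\le K\le4$, the bound $D\le K/2+0.05$ gives $\nu^2\ge7.7K-K^2-0.01>9$. For $4\le K\le8$, the bound $D\le2$ gives $\nu^2\ge5.8K-K^2/4-4>9$. This proves part 1.

If $K\le3/2$, then $D<1$, so $K\ge K_0\ge2D$ and $\mathcal E\ge0$. The function $\frac34K^2-\mathcal E'$ increases for $K\ge K_0$. Its value at $K_0$ is
\[
E\left(2D(1-D)-\tfrac54E-\tfrac12DE+\tfrac34D^2E\right).
\]
This is nonnegative, because $E\le D\le3/4$ and $E<0.1$ give $2D(1-D)\ge1.8E$. This proves part 2.

For part 3, the polynomial \eqref{gold} at $T=-\tr W_B$ is a monic quadratic in $\nu^2$. Its roots are $\nu_{1-k}^2<\nu_k^2$. Indeed, $2e^{i\phi}-e^{-2i\phi}$ is the trace of a matrix with eigenvalues $e^{i\phi},e^{i\phi},-e^{-2i\phi}$, and we may take $\cos\phi=1-k$ or $k$. We have
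\[
8K-K^2-\nu_{1-k}^2=4k^3(2-3k)>0,\qquad 8K-K^2/4-\nu_k^2=4(1-k)^2(4k-1).
\]
As $W_B$ is not elliptic, part 2 gives first $\nu\ge\nu_k$ and then $k\ge1/4$. Next, \eqref{Knu} and $\alpha_1^2-\alpha_2^2\le t^2$ give
\[
0\le(4-D)(K+2D)^2-4D\nu_k^2=4(4k^2-D)(2-2k-D)^2,
\]
so $D\le4k^2$. Finally, $\nu_{1/4}>2.42$ and $d\nu_k/dK=\frac12\sqrt{(1+k)/(1-k)}>0.64$.
\end{proof}

\section{The tiling and its height function}\label{s3}

\subsection{Steps}
Let $H=\langle\iota_2,\iota_3\rangle$. In the real hyperbolic plane, join the fixed point of $H$ to its image under $\iota_1$. The $G$-orbit of this segment cuts the plane into convex $q$-gons and $r$-gons, which we call \emph{tiles}. A tile may have infinitely many sides. Two distinct tiles share at most an edge.

The vertex set is $G/H$. We let $G$ act on $\C^{2,1}$ through the $I_j$, and attach the vector $gP$ to the vertex $gH$. We use the same name for the two when no confusion can result. The $2p$ neighbors of $P$ are the vertices $hI_1P$ with $h\in H$. Call such a neighbor \emph{even} or \emph{odd} according as $h$ is a rotation or a reflection. The two kinds alternate around $P$.

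Given a negative vector $x$, the \emph{height} of $gH$ is $f(gH)=|\ip x{gP}|$. A vertex $w$ is a \emph{step} from $v$ in either of two situations:
\begin{itemize}
\item $w$ is a neighbor of $v$ and $f(w)\le f(v)$.
\item $v,w$ are distinct nonadjacent vertices of a finite tile, $w$ minimizes $f$ on the tile, and neither neighbor of $v$ in the tile is lower than $v$. Such a step is a \emph{jump}.
\end{itemize}

To study the steps from a vertex, we move it to $P$ and scale so that $x=P+z$ with $z\in\C^2$ and $|z|<1$. Put
\[
N=1-|z|^2=-\ip xx,\qquad\delta(y)=1+\ip xy,\qquad\D=\{\delta\in\C:|1-\delta|\le1\}.
\]
Then $f(y)\le f(P)$ exactly when $\delta(y)\in\D$. Since $I_1P=P+2sc_1$,
\begin{equation}\label{del}
\delta(I_1P)=2s\left(t\ip ze-s\right).
\end{equation}

\subsection{Neighbors of opposite parity}

\begin{lemma}[Cap Lemma]
Let $a,b$ be reflections with $aP\ne P$, $bP=P$ and $\Delta(a,b)\le0$. Then $\Re\delta(aP)+\Re\delta(baP)<0$.
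\end{lemma}

\begin{proof}
Define $s,t,e$ for $a$ as we did for $I_1$, and let $e'=(e+be)/2$. By \eqref{del}, the sum is $4s(t\Re\ip z{e'}-s)$. But $t^2|e'|^2=t^2-1+\Delta(a,b)/4\le s^2$.
\end{proof}

\begin{lemma}\label{odd}
Two neighbors of $P$ of opposite parity, both with $\Re\delta\ge0$, lie in a common finite tile through $P$.
\end{lemma}

\begin{proof}
List the reflections of $H$ in cyclic order as $b_j$, with $b_0=I_3$ and $b_1=I_2$. Each exchanges the coordinate axes of $\C^2$, and
\begin{equation}\label{sinus}
\Delta(I_1,b_j)=2-K/D+4\alpha_1\alpha_2\cos(2j\varphi+\text{const}).
\end{equation}
This sinusoid equals $E,F\ge0$ at $j=0,1$. By \eqref{all} it is at most $0$ at $j=-1,2$. Hence it is at most $0$ for every $j\ne0,1$ modulo $p$. By symmetry our two neighbors are $I_1P$ and $b_jI_1P$. The Cap Lemma forces $\Delta(I_1,b_j)>0$. So $j\in\{0,1\}$, and the corresponding tile is finite.
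\end{proof}

\subsection{Neighbors of equal parity}
Let $P_\pm=W^{\pm1}P$. These are consecutive even neighbors, with $P_+=RP_-$. By \eqref{del},
\begin{gather}
\delta_\pm:=\delta(P_\pm)=\xi\pm i\eta,\label{xieta}\\
\xi=2s\big((\alpha_1z_1+\alpha_2z_2)\cos\varphi-s\big),\qquad\eta=2s(\alpha_1z_1-\alpha_2z_2)\sin\varphi .\notag
\end{gather}

\begin{lemma}[Chord Lemma]
Suppose $\tau\ge0$, $0\le\beta<K/D$, and
\begin{equation}\label{S}
\nu\tau+\beta^2D/K\ \ge\ 2+2\beta+\tfrac14(K+2D)(\tau^2-1).
\end{equation}
Then $\Re(\tau\eta-\xi)>\beta$ for every $z$ in the ball.
\end{lemma}

\begin{proof}
We have $\Re(\tau\eta-\xi)\ge2s^2-L|z|$, where
\begin{align*}
L^2&=4s^2\big(\alpha_1^2(\cos\varphi-\tau\sin\varphi)^2+\alpha_2^2(\cos\varphi+\tau\sin\varphi)^2\big)\\
&=s^2\big(4t^2+t^2D(\tau^2-1)-2\tau\nu\big).
\end{align*}
Condition \eqref{S} says that $L^2\le(2s^2-\beta)^2$, and $2s^2=K/D>\beta$.
\end{proof}

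The following choices satisfy \eqref{S}:
\begin{equation}\label{table}
\begin{array}{c|cccc}
&\text{(a)}&\text{(b)},\ K\ge\frac32&\text{(b)},\ 1\le K<\frac32&\text{(b)},\ K<1\\[2pt]\hline
(\tau,\beta)&(0,0)&(1,\frac12)&(2,\frac54)&(2,\frac98)
\end{array}
\end{equation}
The first two columns are immediate from Lemma \ref{par}. In the other two we use $D\le K/2$. The third then reduces to $2\sqrt{8K-K^2}\ge\frac{15}4+\frac32K$. The fourth reduces to
\[
4.84+1.28(K-\tfrac34)\ge\tfrac{17}4+\tfrac34K+\max(0,\tfrac34K-\tfrac{81}{128}).
\]
By concavity it suffices to check each inequality at the two ends of its interval.

By symmetry the Chord Lemma applies to every pair $R^jP_-,R^{j+1}P_-$. Note also that $\delta(R^jP_-)+2s^2$ is a linear combination of $e^{\pm2ij\varphi}$. So the real $j$ with $\Re\delta\ge0$ form an arc shorter than half a period. We call it the \emph{positive arc}.

\subsection{Lines}
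A \emph{line} is a coset $g\langle W\rangle$ in $G$, viewed as the edge path through the vertices $gW^jH$. The lines through $P$ are the $H$-translates of the \emph{base line} $\dots,P_-,P,P_+,\dots$. Define
\begin{equation}\label{Phi}
\Phi_0=|\eta|^2-|\xi|^2-K/2=-\Re(\delta_+\bar\delta_-)-K/2,\qquad\Phi_1=\nu-2\Re\big(\bar\eta(2-\xi)\big).
\end{equation}
From $W^{-1}=I_1R^{-1}$ we get
\begin{equation}\label{Wx}
\ip{W^{-1}x}x=e^{2i\varphi}|z_1|^2+e^{-2i\varphi}|z_2|^2-1-\frac{\delta_+\bar\delta_-}{2s^2}.
\end{equation}
Using \eqref{Knu} and \eqref{xieta}, this becomes
\begin{equation}\label{inv}
2s^2\ip{W^{-1}x}x=\Phi_0+(K/2-2s^2)N+\frac{iK}{K+2D}(\nu N-\Phi_1).
\end{equation}
So $\Phi_0$ and $\Phi_1$ extend to $W$-invariant Hermitian forms in $x$. Put
\[
\kappa=\tfrac12+E,\qquad\kappa'=\frac{\kappa K}{K+2D},\qquad\Phi=\Phi_0+\kappa'\Phi_1 .
\]
The line $g\langle W\rangle$ is \emph{bad} if $K<1$ and both $\Phi_0$ and $\Phi$ are positive at $g^{-1}x$. By invariance this depends only on the line and on $x$. It is an open condition on $x$. When $K<1$ we are in case (b), and $\kappa'\le1/2$.

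\section{The proof}\label{s4}

\subsection{The technical lemmas}
Let $[P,aP]$ be an edge, where $a$ is an $H$-conjugate of $I_1$. Its two tiles contain $baP$ and $b'aP$ respectively, where $(a,b,b')$ is $H$-conjugate to $(I_1,I_2,I_3)$ or to $(I_1,I_3,I_2)$.

\begin{lemma}[Technical Lemma I]
Suppose there is a jump from $P$ in a tile $\mathcal T$ with $n$ sides. We can label the two neighbors of $P$ in $\mathcal T$ as $aP$ and $baP$ so that:
\begin{enumerate}
\item $\Re\delta(aP)\ge0$ and $\Re\delta(abaP)\ge0$.
\item If $n\ge20$, then $|\delta(aP)|\le\frac12$ and $\Re\delta(baP)\ge-\frac54D_n$.
\item $b'aP$ is not a step from $P$.
\item There is no jump from $P$ in either tile sharing an edge at $P$ with $\mathcal T$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Technical Lemma II]
If $K<1$ and both $P_+$ and $P_-$ are steps from $P$, then the base line is bad.
\end{lemma}

\begin{lemma}[Technical Lemma III]
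Suppose the base line is bad. Then:
\begin{enumerate}
\item Every odd neighbor of $P$ has $\Re\delta<-\frac54E$.
\item No even neighbor other than $P_\pm$ is a step from $P$.
\end{enumerate}
\end{lemma}

\subsection{The local picture}

\begin{lemma}\label{local}
Let $x$ be any negative vector and $v$ any vertex.
\begin{enumerate}
\item If $w$ is a step from $v$, then every bad line through $v$ passes through $w$.
\item If no line through $v$ is bad and there are at least two steps from $v$, then all of them lie in one finite tile through $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $v=P$. For part 1 we may assume the base line is bad. A jump would give an odd neighbor with $\Re\delta\ge-\frac54E$, by parts 1 and 2 of Technical Lemma I. So Technical Lemma III leaves only the steps $P_\pm$.

For part 2, define the \emph{leader} of a step. For a jump it is the neighbor $aP$ of Technical Lemma I. Otherwise it is the step itself. Every leader has $\Re\delta\ge0$.

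We claim that two distinct leaders cannot have the same parity. Suppose both are even. The positive arc contains them, and hence contains a run of consecutive even neighbors joining them. In case (a) this contradicts \eqref{table}.

In case (b), \eqref{table} gives $\Re\eta>1/2$ for each consecutive pair in the run. So $\Im\delta$ increases by more than $1$ at each stage. Leaders have $|\Im\delta|\le1$, so the run has one stage, and we may assume the leaders are $P_\pm$. Now $\Re(\tau\eta-\xi)$ is the average of the two numbers $\pm\tau\Im\delta_\pm-\Re\delta_\pm$. Each is at most $\sqrt{1+\tau^2}-1$ if its step is a neighbor, and at most $\tau/2$ if its step is a jump. Since $\sqrt5-1<5/4$ and $\sqrt5/2<9/8$, comparison with \eqref{table} shows that $K<1$ and that neither step is a jump. Technical Lemma II then gives a bad line. This proves the claim.

By the claim and Lemma \ref{odd}, any two leaders are equal or lie in a common finite tile through $P$. If there are no jumps, we are done.

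Suppose there is a jump in $\mathcal T$, with leader $aP$. Every leader is then $aP$, $baP$ or $b'aP$. By parts 3 and 4 of Technical Lemma I, a step outside $\mathcal T$ can only be a jump in $b'\mathcal T$ with leader $b'aP$. Then part 1 of that lemma gives $\Re\delta(abaP)\ge0$ and $\Re\delta(b'abaP)\ge0$. But $\Delta(aba,b')\le0$ by \eqref{all}, so this contradicts the Cap Lemma.
\end{proof}

\subsection{The global picture}
The vertices of a finite tile are sent to distinct points, and so are the ends of an edge. So for generic $x$ the height is injective on every finite tile and every edge, and all steps strictly decrease it. Choose such an $x$ very close to $P$. Then there is no step from $P$. No line through $P$ is bad, since $\Phi_0<0$ at $z=0$.

Let $\mathcal V$ be the set of vertices from which some chain of steps leads to $P$. By part 1 of Lemma \ref{local} and induction on the length of the chain, no bad line meets $\mathcal V$.

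\begin{lemma}\label{proper}
For every $M$, only finitely many $v\in\mathcal V$ have $f(v)\le M$.
\end{lemma}

\begin{proof}
Suppose not. Each vertex is a step from only finitely many vertices. So K\"onig's lemma gives distinct vertices $v_n=g_nH$ in $\mathcal V$, with bounded heights, such that $v_n$ is a step from $v_{n+1}$.

The vectors $g_n^{-1}x$ stay in a compact set of negative vectors. Pass to a subsequence of $n$ along which they converge to some $x'$, and along which $g_n^{-1}v_{n+j}$ is eventually a constant vertex $u_j$ for each $j\ge0$. The $u_j$ are distinct. With respect to $x'$, they have equal heights, no bad line meets them, and $u_j$ is a step from $u_{j+1}$. As the heights are equal, $u_{j+1}$ is also a step from $u_j$. By Lemma \ref{local}, the vertices $u_{j-1},u_j,u_{j+1}$ lie in a finite tile $\mathcal T_j$, which contains every step from $u_j$.

Suppose $\mathcal T_{j+1}\ne\mathcal T_j$. Then these tiles meet exactly in the edge $[u_j,u_{j+1}]$. The other neighbor of $u_j$ in $\mathcal T_{j+1}$ is not a step, so it is higher than $u_j$. Thus $u_j$ is a local minimum in $\mathcal T_{j+1}$, and $u_{j+2}$ is a nonadjacent vertex of the same height. So there is a jump from $u_j$ in $\mathcal T_{j+1}$. It lands outside $\mathcal T_j$, which is a contradiction. Hence all the $u_j$ lie in one finite tile, which is impossible.
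\end{proof}

Next we show that every step $w'$ from a vertex $v\in\mathcal V$ lies in $\mathcal V$. By Lemma \ref{proper} we may use induction on $f(v)$. Some step $w$ from $v$ lies in $\mathcal V$. If $w'\ne w$, then both lie in a finite tile, by Lemma \ref{local}. Every vertex of this tile, except its lowest vertex $m$, has a step within the tile. So there are chains of steps from $w$ to $m$ and from $w'$ to $m$. The first chain and the induction hypothesis give $m\in\mathcal V$. The second then gives $w'\in\mathcal V$.

Every edge is a step in one direction. So $\mathcal V$ contains all neighbors of its members, and $\mathcal V=G/H$. By Lemma \ref{proper}, $G$ acts properly, so its image is discrete. The height has a unique minimum at $H$, so the kernel lies in $H$, where the representation is faithful. This proves Theorem \ref{cases}.

\section{Technical Lemma I}\label{s5}

\subsection{Parts 1 and 2}
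Put $S=\sin^2(\pi/n)$, $\tau_j=\cot(j\pi/n)$ and $\delta_j=\delta((ab)^jP)$. Thus $\delta_1=\delta(aP)$, $\delta_2=\delta(abaP)$ and $\delta_{-1}=\delta(baP)$.

The reflection $b$ fixes $P$ and exchanges the two nontrivial eigenlines of $ab$. Therefore
\[
(ab)^jP=Q+Y\cos(2\pi j/n)+Y'\sin(2\pi j/n),
\]
where $Q,Y,Y'$ are orthogonal and $\ip YY=\ip{Y'}{Y'}<-\ip QQ$. Let $u=\ip xY$ and $v=\ip x{Y'}$. Since $x$ is negative, $|u|^2+|v|^2<|1+u|^2$. So
\begin{equation}\label{ballQ}
|v|^2<1+2\Re u,\qquad\delta_j=\frac{2(v\tau_j-u)}{1+\tau_j^2}\quad(0<j<n).
\end{equation}
Exchanging the two neighbors changes the sign of $v$. We label them so that $\Re v\ge0$.

Suppose the jump lands at position $j$, where $2\le j\le n-2$. Write
\[
\tau=\tau_j=\lambda\tau_1,\qquad\sigma=\tau_1-\tau,\qquad y=v\tau-u,\qquad y_1=v\tau_1-u=\delta_1/2S .
\]
Then $|\lambda|\le\tau_2/\tau_1=1-\frac1{2(1-S)}\le\frac12$. The conditions $\delta_j\in\D$ and $|1-\delta_1|\ge1$ read
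\begin{equation}\label{yy}
|y|^2\le(1+\tau^2)\Re y,\qquad\Re y_1\le S|y_1|^2 .
\end{equation}
So $\Re y\ge0$. Part 1 follows, because $\Re v\ge0$ and $\tau_1>\tau_2\ge\tau$.

Suppose $\lambda\ge0$. Substituting $\sigma v=y_1-y$ and $\sigma u=\tau y_1-\tau_1y$ in \eqref{ballQ}, and using \eqref{yy}, we get
\[
|y_1-y|^2+\frac{2\sigma\tau_1}{1+\tau^2}|y|^2\le\sigma^2+2S\sigma\tau|y_1|^2 .
\]
The minimum of the left side over $y$ is $2S\sigma\tau_1|y_1|^2/(1+S\sigma^2)$. Since $S\tau_1^2\le1$, it follows that
\begin{equation}\label{pos}
|\delta_1|^2\le2S\,\frac{1+S\sigma^2}{1-S\sigma\tau}\le2S\,\frac{1+(1-\lambda)^2}{1-\lambda+\lambda^2}\le4S .
\end{equation}

Suppose $\lambda<0$. Then $\Re u\le-\Re y$, so $|v|^2+2|y|^2/(1+\tau^2)\le1$. Since $y_1=\sigma v+y$ and $\sigma\le\frac32\tau_1$,
\begin{equation}\label{neg}
|\delta_1|^2\le4S^2\Big(\sigma^2+\frac{1+\tau_2^2}2\Big)\le9S(1-S)+\frac S{2(1-S)}\le9.5\,S .
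\end{equation}
For $n\ge20$ both bounds give $|\delta_1|<1/2$. Finally,
\begin{equation}\label{zeta}
\tfrac{1+\lambda}2\,\delta_1+\tfrac{1-\lambda}2\,\delta_{-1}=2Sy=S(1+\tau^2)\delta_j\in\D .
\end{equation}
Together with $2\Re\delta_1\le|\delta_1|^2$, this gives $-\Re\delta_{-1}\le\frac{1+\lambda}{2(1-\lambda)}|\delta_1|^2$. By \eqref{pos} and \eqref{neg}, this is at most $5S=\frac54D_n$. This proves part 2.

\subsection{An identity}
Consider any edge $[P,aP]$; we may take $a=I_1$. Let $(b_0,b_1)=(b,b')$, and write $\delta=\delta(aP)$ and $h=|1-\delta|^2-1$. For $i=0,1$ define
\begin{gather*}
A_i=4-\Delta(a,b_i),\qquad w_i=\delta-\delta(b_iaP),\qquad U_i=w_i/A_i-\delta/2,\\
h_i=|1-\delta(b_iaP)|^2-1,\qquad g_i=h+h_i-(1-1/A_i)|w_i|^2 .
\end{gather*}

If there is a jump from $P$ in the tile containing $aP$ and $b_iaP$, then $g_i\le0$. To see this, let $\mu,\mu'$ be the weights in \eqref{zeta}, in the appropriate order. Then \eqref{zeta} gives $\mu h+\mu'h_i\le\mu\mu'|w_i|^2$. Also $h,h_i\ge0$ and $\mu,\mu'\le1-1/A_i$.

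Let $e^\perp\in\C^2$ be a unit vector orthogonal to $e$. Put $\Pi=t^2|\ip z{e^\perp}|^2$ and $M=1-\delta/2$. Scale the polar vector of $b_i$ to have the form $e/t+\lambda_ie^\perp$. Its squared length is then $4/A_i$, and the Gram determinant of these two vectors gives $|\lambda_0-\lambda_1|^2=4t^2D/(A_0A_1)$. Direct expansion gives
\begin{gather*}
U_i=\frac{s^2}{t^2}M+s\bar\lambda_i\ip z{e^\perp},\qquad t^2N=|M|^2-\frac{t^2}{4s^2}|\delta|^2-\Pi,\\
g_i=\tfrac12(4-A_i)h+A_i\big(2\Re(\bar MU_i)+|U_i|^2-\tfrac14|\delta|^2\big).
\end{gather*}
Use the first two equations to eliminate $\Re(\bar MU_i)$ from the third. We find
\[
g_i=(4-A_i)(h/2-\Pi)+(2+s^{-2})A_i|U_i|^2+A_is^2N,\qquad|U_0-U_1|^2=\frac{2K\Pi}{A_0A_1}.
\]
Put $\theta=(E+F)/2$, so that $A_0+A_1=8-2\theta$. Since $N>0$,
\begin{gather}
g_0+g_1>\theta h+\mathcal S,\label{gg}\\
\mathcal S=\Big(2+\frac{2D}K\Big)\big(A_0|U_0|^2+A_1|U_1|^2\big)-\frac\theta KA_0A_1|U_0-U_1|^2 .\notag
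\end{gather}

\subsection{Parts 3 and 4}
We claim that $\mathcal S\ge\gamma A_1|U_1|^2$ for some $\gamma>0$ such that
\begin{equation}\label{gam}
\frac1\gamma+\frac1{A_1-1}\le\frac{A_1}{4(1-\theta)}\qquad\text{if }\theta<1 .
\end{equation}

In case (a), the Cauchy--Schwarz inequality allows $\gamma=2+(2D-\theta(8-2\theta))/K$. This is positive, since $2K+2D\ge10$. If $\theta<1$, then $K\ge8-2D$ gives $\gamma\ge2-\theta$. Also $A_1-1\ge2-\theta$ and $A_1\ge4-2\theta$. So \eqref{gam} follows from $(2-\theta)^2\ge4(1-\theta)$.

In case (b), put $\rho=\theta/K<0.131$, and note that $D/K\ge\rho$. Minimizing over $U_0$, and using $A_i\le4$, allows $\gamma=2(1+\rho)(1-3\rho)/(1-\rho)>1.57$. As $A_1>3.9$, the left side of \eqref{gam} is less than $1$. The right side is at least $1$. This proves the claim.

If both tiles of an edge contained jumps from $P$, we would have $g_0,g_1\le0\le h$. This contradicts \eqref{gg}, and proves part 4.

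For part 3 we have $g_0\le0$, and part 1 gives $0\le h\le|\delta|^2$. By \eqref{gg},
\[
h_1>-(1-\theta)h+A_1\big(\gamma|U_1|^2+(A_1-1)|U_1+\delta/2|^2\big).
\]
If $\theta\ge1$, this shows that $h_1>0$. If $\theta<1$, the last term is at least $(1-\theta)|\delta|^2$ by \eqref{gam}, and again $h_1>0$.

\section{Technical Lemma II}\label{s6}

We use the notation of part 3 of Lemma \ref{par}. Put
\[
k=\cos\phi,\qquad\sigma=\sin\phi>0.866,\qquad\epsilon=1-2k\in(0,\tfrac12].
\]
Let $\xi_1=\Re\xi$ and $\eta_1=\Re\eta$, and define
\[
m=\sigma-\eta_1,\qquad\ell=\sigma\eta_1-(1-k)(\xi_1+2k).
\]
Both vanish at $(\xi,\eta)=(1-k,\sigma)$. When $W$ is parabolic, these are the coordinates of its fixed point.

\subsection{Locating the point}
For $\tau=\sigma/(1-k)$ and $\beta=2k$, condition \eqref{S} is exactly $\nu\ge\nu_k$. So the Chord Lemma gives $\ell>0$.

Since $\delta_\pm\in\D$, the point $(\xi_1,\eta_1)$ lies in the unit disk centered at $(1,0)$. The line $\ell=0$ meets the boundary of this disk at $(1-k,\sigma)$ and $(2k^2,2k\sigma)$. Hence
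\begin{equation}\label{seg}
0\le m\le\sigma\epsilon,\qquad0\le\xi_1\le1-k,\qquad\ell\le\sqrt{1+\epsilon}-1-\frac\epsilon2+\frac{\epsilon^2}2\le0.41\epsilon^2 .
\end{equation}

The pair $(\xi_1,\eta_1)$ is the value of $(\xi,\eta)$ at $\Re z$. By \eqref{Knu} and \eqref{xieta}, the expression
\begin{align*}
\mathcal B(\nu)={}&(K+2D)\big(4(4-D)\eta_1^2+4D\xi_1^2+8K\xi_1+K^2+2KD-8K\big)\\
&-16\nu\eta_1(K+D\xi_1)+4K\nu^2
\end{align*}
equals $-16KD(4-D)\alpha_1^2\alpha_2^2(1-|\Re z|^2)$, which is at most $0$. By \eqref{seg} and $D\le4k^2$, we have $2\eta_1(K+D\xi_1)\le K\nu_k$. So the polynomial $\mathcal B$ increases on $[\nu_k,\infty)$, and $\mathcal B(\nu_k)\le0$. In terms of $m$ and $\ell$,
\begin{align*}
\frac{\mathcal B(\nu_k)}{16(2-2k-D)}={}&\frac{k(2-2k-D)}{1-k}(m^2-2k\ell)+\frac{D\sigma\ell}{(1-k)^2}(\sigma\epsilon-m)\\
&+\frac{D(K+2D)\,\ell^2}{4(1-k)^2(2-2k-D)} .
\end{align*}
The last two terms are nonnegative. Therefore
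\begin{equation}\label{curv}
m^2\le2k\ell .
\end{equation}

\subsection{Evaluating the forms}
We show that $\Phi_0+\omega\Phi_1>0$ for every $\omega\in[0,\frac12]$. This covers both $\Phi_0$ and $\Phi$. Define
\[
\gamma=1-\frac{\omega\sigma}{1-k},\qquad\chi=\frac{1+k\gamma}\sigma,\qquad A+iB=-(1+i\omega)e^{-2i\phi}.
\]
Then $A=k\gamma+\epsilon\sigma\chi$. The function $1-\frac12\sqrt{(1+k)/(1-k)}$ is concave, so its values at $k=1/4$ and $k=1/2$ give
\[
\gamma\ge0.13+0.44\epsilon\ge0.478\sqrt\epsilon .
\]
In particular $A>0$. Define real numbers $u_\pm,v_\pm$ by
\[
u_+-iv_+=1-e^{i\phi}(1-\delta_+),\qquad u_--iv_-=1-e^{i\phi}(1-\bar\delta_-).
\]
Since $\delta_\pm\in\D$, we have $u_\pm\ge0$. Expanding \eqref{Phi} about $(1-k,\sigma)$ gives
\begin{gather*}
\Phi_0+\omega\Phi_1=\omega(\nu-\nu_k)+2\gamma\ell+\mathcal Q,\\
\mathcal Q=\Re\big((A+iB)(u_+-iv_+)(u_--iv_-)\big).
\end{gather*}
Now
\[
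A\mathcal Q=(A^2+B^2)u_+u_--(Av_+-Bu_+)(Av_--Bu_-),
\]
and the two factors $Av_\pm-Bu_\pm$ have average $\gamma m+\chi\ell$. So $A\mathcal Q\ge-(\gamma m+\chi\ell)^2$. By \eqref{curv},
\[
A(\Phi_0+\omega\Phi_1)\ge2\gamma A\ell-(\gamma m+\chi\ell)^2\ge2\gamma\chi\ell\Big(\sigma\epsilon-m-\frac{\chi\ell}{2\gamma}\Big).
\]
It remains to see that the last factor is positive. By \eqref{seg}, \eqref{curv} and $k\sqrt\epsilon<0.2$,
\[
\frac1\epsilon\Big(m+\frac{\chi\ell}{2\gamma}\Big)\le0.641\sqrt{1-\epsilon}+\frac{0.41}{2\sigma}\Big(\frac\epsilon\gamma+k\epsilon\Big)\le0.641\sqrt{1-\epsilon}+0.545\sqrt\epsilon .
\]
By the Cauchy--Schwarz inequality this is less than $0.85$, and $0.85<\sigma$.

\section{Technical Lemma III}\label{s7}

Here $3/4\le K<1$ and $D\le K/2$. So $s\ge1$, $p\ge9$, $\nu\ge2.42$ and $\kappa<0.6$. Put $\tau=\tan\varphi$ and $\Omega=|z_1|^2-|z_2|^2$.

\subsection{Part 1}
We first show that $\Phi>0$ implies
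\begin{equation}\label{deep}
\Omega>\kappa\tau|z|^2 .
\end{equation}
Let $Z_j=\alpha_jz_j$ and $\beta_\pm=1\pm\kappa\tau$. Completing the square gives
\begin{align*}
\frac{\Re\big((1+i\kappa)\delta_+\bar\delta_-\big)}{4s^2}={}&\frac{|\beta_-Z_1+\beta_+Z_2-s\beta_+\beta_-\cos\varphi|^2}{\beta_+\beta_-}\\
&+(1+\kappa^2)\Big(s^2-\frac{2|Z_1|^2}{\beta_+}-\frac{2|Z_2|^2}{\beta_-}\Big)\sin^2\varphi .
\end{align*}
Drop the first term on the right and use \eqref{Wx}. This bounds $\Psi=\Re\big((1+i\kappa)\ip{W^{-1}x}x\big)$ above by an affine function of $(|z_1|^2,|z_2|^2)$, which vanishes at $(\beta_+/2,\beta_-/2)$. Explicitly,
\begin{gather*}
\Psi\le\lambda(\Omega-\kappa\tau|z|^2)-\big(1+(1+\kappa^2)K/4\big)N,\\
\frac{2\lambda}\tau=\frac{1+\kappa^2}{1-\kappa^2\tau^2}\big(\nu-\kappa(D+K/2)\big)-\kappa(4-D).
\end{gather*}
We have $\lambda>0$, because $\nu-\kappa>1.8>4\kappa/(1+\kappa^2)$. By \eqref{inv},
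\[
\Phi=2s^2(\Psi+N)+\Big(\kappa'\nu-\frac K2\Big)N\le2s^2\lambda(\Omega-\kappa\tau|z|^2)+\Big(\kappa'\nu-\frac K2-\frac{K^2}{4D}\Big)N .
\]
The coefficient of $N$ on the right is at most $0$, because
\[
\kappa\nu\le0.6\sqrt{8K}\le2K\le(K+2D)^2/4D .
\]
This proves \eqref{deep}.

Let $d=2-K/D+4\alpha_1\alpha_2$ be the maximum of the sinusoid \eqref{sinus}. Its values at integers are at most $E$, and one of them has phase within $\varphi$ of the peak. Since $\sec\varphi-1\le\frac12\tan^2\varphi\le D/7$ and $D\ge E$,
\[
d\le E+(K/D-2+E)D/7\le\tfrac34E+\tfrac17 .
\]
Suppose an odd neighbor has $\Re\delta\ge-\frac54E$. Reflections in $H$ exchange the two axes, so \eqref{del} gives
\[
(s^2-\tfrac54E)|z|^2\le(\alpha_2|z_1|+\alpha_1|z_2|)^2\le(s^2+d/4)|z|^2-\tfrac12(\alpha_1^2-\alpha_2^2)\Omega .
\]
By \eqref{Knu}, $\alpha_1^2-\alpha_2^2\ge\nu/4\tau$. Since $E<0.098$, we conclude that
\[
\Omega\le\frac4{2.42}\Big(\frac{23}8E+\frac1{14}\Big)\tau|z|^2\le\kappa\tau|z|^2 .
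\]
This contradicts \eqref{deep}.

\subsection{Part 2}
Here we use only $\Phi_0>0$. Suppose an even neighbor other than $P_\pm$ is a step. Number the even neighbors in the order given by $R$, starting with this one at $0$. Write their values of $\delta$ as $u_l+iv_l$. From \eqref{del} and \eqref{table},
\begin{gather}
u_{l+1}+u_{l-1}=(2-D)u_l-K,\qquad v_{l+1}+v_{l-1}=(2-D)v_l,\label{rec}\\
v_{l+1}-v_l>\tfrac98+\tfrac12(u_l+u_{l+1}).\label{rise}
\end{gather}
These relations are preserved if we reverse the numbering and conjugate. So we may assume that $P_\pm$ have numbers $j$ and $j+1$, with $j\ge1$ and $(2j+1)\varphi\le\pi$. The hypothesis $\Phi_0>0$ reads
\begin{equation}\label{obt}
u_ju_{j+1}+v_jv_{j+1}<-K/2 .
\end{equation}

We first bound $j$. Since $|\eta|^2\le Kt^2/2$, the inequality $\Phi_0>0$ gives $|\xi|<2s^2\sin\varphi$. As $\varphi\le20^\circ$, it follows that $\Re(\alpha_1z_1+\alpha_2z_2)>0.7s$. We have $s/t\ge1/\sqrt2$, so the Euclidean angle between $z$ and $(\alpha_1,\alpha_2)$ is less than $61^\circ$. Since $u_0\ge0$, the angle between $z$ and the $R$-translate of $e$ belonging to neighbor $0$ is at most $45^\circ$. These two directions make the angle $(2j+1)\varphi$. So $(2j+1)\varphi<106^\circ$, and $2(j+1)\varphi<\pi-2\varphi$.

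By \eqref{rec}, \eqref{rise} and $u_0+iv_0\in\D$,
\[
\tfrac12(v_1-v_{-1})>\tfrac98+\tfrac14\big((4-D)u_0-K\big)\ge\tfrac78(1+u_0)\ge\sqrt{2u_0}\ge|v_0| .
\]
Therefore, for $1\le l\le j+1$,
\[
v_l=v_0\cos2l\varphi+\frac{v_1-v_{-1}}2\cdot\frac{\sin2l\varphi}{\sin2\varphi}\ge0 .
\]
So \eqref{obt} forces $u_ju_{j+1}<0$. The positive arc contains $0$ and is shorter than half a period. Hence $u_j>0$ and $u:=u_{j-1}\ge0$.

Since $v_{j-1}\ge-1$, \eqref{rise} gives $v_j>\frac18+\frac u2$. By \eqref{rec}, $v_{j+1}\ge v_j-v_{j-1}>\frac98+\frac u2$. Also by \eqref{rec}, and since $2-D\ge3/2$, we have $u_ju_{j+1}\ge-(K+u)^2/6$. Adding these estimates and using $K<1$,
\[
u_ju_{j+1}+v_jv_{j+1}\ge-\frac{K+2u+u^2}6+\frac{5u}8+\frac{u^2}4\ge-\frac K6 .
\]
This contradicts \eqref{obt}, and completes the proof.

\end{document}
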